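\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\J}{\mathcal{J}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sgn}{sgn}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Supercritical fractional KdV equation]{Self-similar blowup for the supercritical fractional KdV equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that smooth, compactly supported data can blow up in finite time for the fractional KdV equation $u_t+uu_x-|D|^\alpha u_x=0$ throughout the energy supercritical range $0<\alpha<1/3$, and also for $\alpha$ slightly below $1/2$. The same holds for generalized Fornberg-Whitham equations of the same order. Unlike in wave breaking, the amplitude itself becomes infinite. It grows like $(T_*-t)^{-\alpha/(1+\alpha)}$, and the rescaled solution converges to a smooth self-similar profile in which dispersion and nonlinearity are in balance. For $0<\alpha<1/3$ there are infinitely many such profiles.
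\end{abstract}

\maketitle

\section{Introduction}

We study the formation of singularities for real solutions of
\begin{equation}\label{eq}
u_t+uu_x-Lu_x=0,\qquad x\in\R,
\end{equation}
where $L$ is a Fourier multiplier whose symbol $p$ is real, even, and satisfies
\begin{equation}\label{symbol}
\sup_{\xi\in\R}\,|\xi|\,\big|p(\xi)-|\xi|^\alpha\big|<\infty .
\end{equation}
The main example is the fractional KdV (fKdV) equation, for which $L=D^\alpha$ has symbol $|\xi|^\alpha$. A second one is the generalized Fornberg-Whitham equation, $p(\xi)=(1+\xi^2)^{\alpha/2}$. (The exponent called $\alpha$ in \cite{SW} for this equation is our $\alpha+1$.) The fKdV equation conserves the mass $\int u^2$ and the energy $\int\frac12|D^{\alpha/2}u|^2-\frac16u^3$. It is mass critical at $\alpha=1/2$ and energy critical at $\alpha=1/3$.

For $-1\le\alpha<0$ the dispersive term has order less than one, and singularities are well understood. Blowup was shown in \cite{CCG}, and wave breaking (bounded amplitude, unbounded slope) in \cite{Hur,SW0,Yang,OP}. For the generalized Fornberg-Whitham equation with still weaker dispersion, Saut and Wang \cite{SW} described the breaking solution precisely. In all these results the dispersion is negligible at the singularity, which is that of the Burgers equation. At the other end, fKdV is globally well-posed in the energy space for $6/7<\alpha<1$ \cite{MPV}.

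For $0<\alpha\le1/2$, Klein and Saut \cite{KS} conjectured that blowup occurs and that it is not wave breaking, and they supported this by simulations. They expected a mechanism similar to that of the generalized KdV equations when $1/3<\alpha\le1/2$. They expected a different one when $0<\alpha<1/3$, where there are no solitary waves \cite{LPS}. Both ranges are listed as open in \cite{SW}. The closest rigorous results concern stronger dispersion and higher power nonlinearities, and are built on a solitary wave: see \cite{MM} for the critical generalized KdV equation, \cite{Koch,Lan} for the slightly supercritical one, and \cite{MP} for the modified Benjamin-Ono equation.

Here we prove finite time blowup for every $\alpha\in(0,1/3)$ and for every $\alpha$ in an interval $(\alpha_0,1/2)$. To our knowledge, no blowup of smooth solutions was known for any $\alpha\in(0,1/2)$. The values $1/3\le\alpha\le\alpha_0$ and $\alpha=1/2$ are not covered, and we do not claim that the blowup is stable.

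For $\alpha<1/3$ we start from the singular steady state $c_*|x|^{-\alpha}$ of fKdV, which is scale invariant, and replace its singularity by a strongly concentrated smooth steady state. The tail of the latter oscillates around $c_*|x|^{-\alpha}$, periodically in $\log|x|$, so the matching succeeds for a sequence of concentration scales. This mechanism is known for the supercritical heat equation \cite{Troy,BQ,CRS} and wave equation \cite{Kim}, where the profile solves a radial ODE. Our profile equation is nonlocal, is not elliptic at $+\infty$, and has no reflection symmetry. We deal with this in three ways. First, we work with Fourier transforms that are holomorphic in a sector, in the spirit of complex scaling \cite{AC}; the linearized equation then has the form identity plus compact. Second, we give different weights to the even and odd parts, and treat the position of the core as an unknown. Third, the Mellin transform turns the linearization at $c_*|x|^{-\alpha}$ into a difference equation, and a Liouville theorem for it replaces the ODE analysis. The smooth steady state and its leading asymptotics were obtained in \cite{ACGW}, and its nondegeneracy rests on \cite{FLS}.

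For $\alpha$ near $1/2$ the profile bifurcates from the solitary wave, as in Koch's work \cite{Koch}. In both ranges we pass from the profile to compactly supported data by the scheme of \cite{CRS,MRRS}. The required estimate for the linearized flow uses a correction of the energy in the manner of Doi \cite{Doi}.

Section \ref{s:main} introduces the profile equation and states the results. Section \ref{s:mellin} collects properties of two Mellin multipliers. Sections \ref{s:inner} and \ref{s:outer} treat the inner and outer linear problems. The profiles are constructed in Sections \ref{s:glue} and \ref{s:half}, and Theorem \ref{main} is proved in Section \ref{s:proof}. The steady state is constructed in the appendix.

\section{Preliminaries and Main results}\label{s:main}

\subsection{Notation and conventions}
We normalize the Fourier transform by $f(x)=\int\hat f(\xi)e^{ix\xi}d\xi$, so that $\widehat{fg}=\hat f*\hat g$. We set
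\[
m=1+\alpha,\quad \nu=\frac{1-\alpha}2,\quad d=\frac{1-3\alpha}2,\quad \gamma=1-d,\quad
\Lambda=\alpha+y\partial_y,\quad \Theta=\xi\partial_\xi .
\]
For $k\ge2$ let $Y^k=\dot H^\nu\cap\dot H^k$. Since $\nu<1/2$, this is a Hilbert space in which $C_c^\infty$ is dense, and $\|\hat w\|_{L^1}+\|w'\|_{H^{k-1}}\lesssim\|w\|_{Y^k}$. For $0<\re a<1$,
\begin{equation}\label{riesz}
\int|\xi|^{a-1}e^{ix\xi}d\xi=\mathsf c(a)|x|^{-a},\qquad
\mathsf c(a)=\frac{2^a\sqrt\pi\,\Gamma(a/2)}{\Gamma((1-a)/2)} .
\end{equation}
Thus $I=D^{-\alpha}$ is the convolution with $\mathsf c(\alpha)^{-1}|x|^{\alpha-1}$.

A \emph{sector} is a set $S_\vartheta=\{\xi\neq0:|\arg\xi|<\vartheta\}$. For $g$ holomorphic on a sector we write
\[
g^*(\xi)=\overline{g(\bar\xi)},\qquad g_+=\frac{g+g^*}2,\qquad g_-=\frac{g-g^*}{2i}.
\]
We always extend $g$ to $-S_\vartheta$ by $g(-\xi)=g^*(\xi)$, so that $g_+$ and $ig_-$ are its even and odd parts. By Cauchy's estimate, a bound $O(|\xi|^a)$ for $g$ passes to all $\Theta^jg$ on any narrower sector. A function is \emph{rapidly decreasing} if it is $O(|\xi|^{-n})$ at infinity for every $n$.

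\subsection{The self-similar transformation}
For $u_0\in H^\infty$, the energy method gives a unique local solution of \eqref{eq} in $C([0,T),H^\infty)$. It depends continuously on $u_0$ and persists while $\|u_x\|_{L^\infty}$ is bounded (see e.g.\ \cite{ABFS}). Given $T_*>0$, put
\[
\rho(t)=\big(m(T_*-t)\big)^{1/m},\quad s=-\log\rho,\quad y=x/\rho,\quad u(x,t)=\rho^{-\alpha}v(y,s).
\]
Then \eqref{eq} becomes
\begin{equation}\label{ss}
v_s+\Lambda v+vv_y=L_sv_y,
\end{equation}
where $L_s$ has symbol $e^{-\alpha s}p(e^s\xi)$. By a \emph{profile} we mean a real solution $V\ne0$ of
\begin{equation}\label{profile}
\Lambda V+VV'=D^\alpha V'
\end{equation}
such that $|\hat V|+|\Theta\hat V|\le C_n|\xi|^{\alpha-1}\langle\xi\rangle^{-n}$ for every $n$. A profile is smooth, tends to $0$ at infinity, belongs to every $Y^k$, and has $yV'\in L^\infty$.

\subsection{The profile equation in Fourier variables}
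For $0<\alpha<1/2$ let $N=\int_\R|\eta|^{\alpha-1}|1-\eta|^{\alpha-1}d\eta$ and $c_0=2/N$. Define
\[
b(\eta)=\frac{|\eta|^{\alpha-1}|1-\eta|^{\alpha-1}}N,\qquad
\B(f,g)(\xi)=\int_\R b(\eta)f(\xi\eta)g(\xi(1-\eta))\,d\eta .
\]
We look for $V$ in the form $\hat V(\xi)=c_0e^{-i\mu\xi}|\xi|^{\alpha-1}g(\xi)$ with $\mu\in\R$. Since $\Lambda$ acts as $\alpha-1-\Theta$ on Fourier transforms, \eqref{profile} is equivalent to
\begin{equation}\label{geq}
g-i\xi^{-\alpha}g'=\B(g,g)+\mu\xi^{-\alpha}g,\qquad\xi>0 .
\end{equation}
Any nonzero solution that is bounded, holomorphic and rapidly decreasing on a sector gives a profile. The solution $g=1$, $\mu=0$ is the singular steady state $c_*|y|^{-\alpha}$, where $c_*=c_0\mathsf c(\alpha)$.

\subsection{Main results}

\begin{theorem}\label{main}
There is $\alpha_0\in(1/3,1/2)$ with the following property. Let $\alpha\in(0,1/3)\cup(\alpha_0,1/2)$ and let $p$ satisfy \eqref{symbol}. Then there exist a profile $V$ and $\delta>0$ such that, for every sufficiently small $T_*>0$, some real $u_0\in C_c^\infty(\R)$ generates a solution $u\in C([0,T_*),H^\infty)$ of \eqref{eq} for which the following hold.

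\noindent{\rm(I)} The solution is asymptotically self-similar:
\[
\|\rho(t)^\alpha u(\rho(t)\,\cdot,t)-V\|_{Y^4}\le(\rho(t)/\rho(0))^\delta .
\]
{\rm(II)} The amplitude blows up:
\[
\lim_{t\to T_*}\big(m(T_*-t)\big)^{\frac{\alpha}{1+\alpha}}\|u(t)\|_{L^\infty}=\|V\|_{L^\infty}>0 .
\]
{\rm(III)} The slope blows up:
\[
\lim_{t\to T_*}m(T_*-t)\|u_x(t)\|_{L^\infty}=\|V'\|_{L^\infty}>0 .
\]
{\rm(IV)} As $T_*\to0$, $u_0\to0$ in $H^a$ for every $a<\frac12-\alpha$.
\end{theorem}

The proof applies to any profile $V$. Profiles are supplied by the next result.

\begin{theorem}\label{profiles}
{\rm(I)} For $0<\alpha<1/3$ there is a sequence of distinct profiles converging to $c_*|y|^{-\alpha}$ in the sense of distributions.

\noindent{\rm(II)} There is $\alpha_0\in(1/3,1/2)$ such that a profile exists for every $\alpha\in(\alpha_0,1/2)$.
\end{theorem}

Since $\alpha/2<1/2-\alpha$ for $\alpha<1/3$, we also obtain the following.

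\begin{corollary}
For $0<\alpha<1/3$, the fKdV and generalized Fornberg-Whitham equations have $C_c^\infty$ data, arbitrarily small in $H^{\alpha/2}$, whose solutions become unbounded in arbitrarily short time.
\end{corollary}

In Sections \ref{s:mellin}--\ref{s:glue} and in the appendix, $\alpha\in(0,1/3)$ is fixed. Then $d>0$ and $3\alpha<\gamma<1$.

\section{Lemmas on Mellin multipliers}\label{s:mellin}

For $\eta>0$ let $q_\pm(\eta)=2(b(\eta)\pm b(-\eta))>0$, and set
\[
K_\pm f(\xi)=\int_0^\infty q_\pm(\eta)f(\xi\eta)\,d\eta,\qquad k_\pm(z)=\int_0^\infty q_\pm(\eta)\eta^z\,d\eta .
\]
Then $2\B(h,1)=K_+h_++iK_-h_-$ and $K_\pm\xi^z=k_\pm(z)\xi^z$. The integral defining $k_\pm$ converges when $\re z\in\Sigma_\pm$, where
\[
\Sigma_+=(-\alpha,1-2\alpha),\qquad\Sigma_-=(-1-\alpha,2-2\alpha).
\]
Both intervals are centered at $d$. We have $k_+(0)=2$, and $k_\pm(z)\to0$ as $|\im z|\to\infty$, uniformly on closed substrips.

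\begin{lemma}\label{l:symbol}
{\rm(i)} $\im k_\pm(a+it)$ has the sign of $(a-d)t$. Moreover $-t\im k_+(it)\gtrsim t^2(1+t^2)^{-2}$.

\noindent{\rm(ii)} $k_+>1$ on $\Sigma_+$. In its strip, $1-k_+$ has exactly two zeros. They are simple and have the form $z_\pm=d\pm i\omega$ with $\omega>0$.

\noindent{\rm(iii)} In its strip, $1-k_-$ vanishes exactly at $-3\alpha$ and $1$, and $k_->1$ on $\Sigma_-\setminus[-3\alpha,1]$.

\noindent{\rm(iv)} If $a\ne d$ and $k_\pm(a)>1$, the closed curve $t\mapsto1-k_\pm(a+it)$ has winding number $\sgn(a-d)$ about $0$.
\end{lemma}

\begin{proof}
Write $(1-\eta)^{\alpha-1}=\sum a_n\eta^n$, where $a_n>0$. Expanding $q_\pm$ on $(0,1)$ and on $(1,\infty)$ gives
\[
k_\pm(d+w)=\frac8N\sum_{(-1)^n=\pm1}\frac{a_n(n+\nu)}{(n+\nu)^2-w^2}.
\]
The imaginary part of every term has the sign of $\im w^2$. This gives (i), the lower bound coming from the term $n=0$, and (i) implies (iv). It also shows that $k_\pm=1$ forces $w^2\in\R$. As a function of real $w^2$ below the first pole, $k_\pm$ increases from $0$ to $\infty$ with positive derivative. The symmetry $b(\eta)=b(1-\eta)$ gives $k_-(1)=2\lim_{X\to\infty}\int_{-X}^X\eta b\,d\eta=1$. Since $2d-1=-3\alpha$, (iii) follows.

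For (ii) it remains to show that $k_+(d)>1$. By \eqref{riesz}, $k_+(z)$ is a constant multiple of $\mathsf c(\alpha+z)/\mathsf c(2\alpha+z)$. The product formula for $\Gamma$ then yields
\[
\frac{k_+(d)}{k_+(0)}=\prod_{j\ge0}\frac{1-d^2(\nu+2j)^{-2}}{1-d^2(\nu+\alpha+2j)^{-2}} .
\]
The factor $j=0$ equals $\frac{(1-2\alpha)(1+\alpha)^2}{2(1-\alpha)^3}$, which exceeds $\frac1{2(1-\alpha)}$ because $1-2\alpha-\alpha^2>0$. As $d<1/2$, the factor of index $j\ge1$ is at least $1-\alpha/(15j^3)$, so the product of these factors exceeds $1-\alpha$. Hence $k_+(d)>k_+(0)/2=1$.
\end{proof}

For $A\in\C$ we put $\Omega_A(\xi)=\frac12(A\xi^{z_+}+\bar A\xi^{z_-})$, so that $K_+\Omega_A=\Omega_A$.

\begin{lemma}\label{l:conv}
{\rm(i)} If $a\in\Sigma_\pm$ and $k_\pm\neq1$ on the line $\re z=a$, then $1-K_\pm$ is invertible on $\xi^aL^\infty(0,\infty)$.

\noindent{\rm(ii)} Let $0<a<1-2\alpha$. A real solution of $f=K_+f$ with $|f|\lesssim1+\xi^a$ equals some $\Omega_A$. In particular it vanishes if $a<d$.
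\end{lemma}

\begin{proof}
In the variable $\log\xi$ the operators are convolutions, and (i) is Wiener's lemma. Part (ii) is the classical description of exponentially bounded solutions of a homogeneous convolution equation: if the kernel decays at a faster exponential rate than the solution grows, the solution is an exponential polynomial attached to the zeros of the symbol \cite[Theorem 146]{Tit}.
\end{proof}

For $F=F^*$ we have $2\B(h,F)=T^F_+h_++iT^F_-h_-$, where
\begin{gather*}
T_\pm^Ff(\xi)=\int_0^\infty t^F_\pm(\xi,\eta)f(\xi\eta)\,d\eta,\\
t_\pm^F(\xi,\eta)=2b(\eta)F(\xi|1-\eta|)\pm2b(-\eta)F(\xi(1+\eta)).
\end{gather*}
These kernels satisfy
\begin{equation}\label{kernel}
|t^F_\pm(\xi,\eta)|\lesssim q_\pm(\eta)\sup_{x\ge|1-\eta|}\big(|F|+|\Theta F|\big)(x\xi).
\end{equation}
For $t_-^F$, this follows by integrating $\partial_x(x^{\alpha-1}F(x\xi))$ from $|1-\eta|$ to $1+\eta$.

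To prove decay we use the following remark. If $M$ is bounded and $0\le M(x)\le o(1)M(x/2)+O(x^{-n})$ as $x\to\infty$ for every $n$, then $M$ is rapidly decreasing. We also note that $\max(|\eta|,|1-\eta|)\ge1/2$. Hence, with $M(x)=\sup_{|\xi|\ge x}|g|$,
\begin{equation}\label{decay}
\sup_{|\xi|\ge x}|\B(g,g)|\le2M(x/2)\int b(\eta)M(x|\eta|)\,d\eta .
\end{equation}
The last lemma provides compactness up to the boundary of a sector.

\begin{lemma}\label{l:weak}
Let $f_n$ be uniformly bounded and holomorphic on $S_\vartheta$, with $f_n\to0$ locally uniformly. Let $\xi_n\in S_\vartheta$ with $|\xi_n|=1$, and let $t_n$ converge in $L^1(0,\infty)$. Then $\int_0^\infty t_n(\eta)f_n(\xi_n\eta)\,d\eta\to0$.
\end{lemma}

\begin{proof}
We may replace $t_n$ by its limit. By linearity and density we may take this limit to be $\eta^{-1}e^{-(\log\eta-a)^2}$ with $a\in\R$. By Cauchy's theorem the integral then equals $\int_0^\infty e^{-(\log\eta-\log\xi_n-a)^2}f_n(\eta)\,d\eta/\eta$, which tends to $0$ by dominated convergence.
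\end{proof}

\section{The inner problem}\label{s:inner}

The following lemma is proved in the appendix.

\begin{lemma}\label{l:steady}
The equation $D^\alpha U=\frac12U^2$ has a smooth, even, positive solution, nonincreasing on $(0,\infty)$, with $U(0)=1$ and $\hat U=c_0|\xi|^{\alpha-1}G$. The function $G=G^*$ is bounded, holomorphic and rapidly decreasing on a sector. On this sector $G=\B(G,G)$ and, for some $A_0\in\C$,
\begin{equation}\label{Gexp}
G=1+\Omega_{A_0}+O(|\xi|^{5d/4}).
\end{equation}
\end{lemma}

The functions $\Lambda U$ and $U'$ solve $D^\alpha H=UH$. Equivalently, $T^G_+(\Theta G)=\Theta G$ and $T_-^G(\xi G)=\xi G$. We use the following case of \cite[Theorem 1]{FLS}: if $U$ is bounded, Lipschitz, even and nonincreasing on $(0,\infty)$, then a bounded even solution of $D^\alpha H=UH$ that vanishes at infinity and at $0$ is identically zero.

\begin{lemma}\label{l:inner}
{\rm(i)} A bounded solution of $f=T_+^Gf$ on $(0,\infty)$ is a multiple of $\Theta G$.

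\noindent{\rm(ii)} A solution of $f=T_-^Gf$ on $(0,\infty)$ with $|f|\lesssim\xi^{-\gamma}$ is a multiple of $\xi G$.

\noindent{\rm(iii)} $A_0\neq0$.
\end{lemma}

\begin{proof}
We may assume that $f$ is real.

\emph{Step 1: decay.} Suppose that $f=T_\pm^Gf$ and $|f|\lesssim\xi^a$ with $a\in\Sigma_\pm$. Put $M(x)=\sup_{\xi\ge x}\xi^{-a}|f|$. Splitting the integral at $\eta=1/2$ and using \eqref{kernel}, we get $M(x)\le O(x^{-n})+o(1)M(x/2)$. So $f$ is rapidly decreasing.

\emph{Step 2: regular solutions.} Let $f$ be as in (i), and define $H$ by $\hat H=|\xi|^{\alpha-1}f(|\xi|)$. Then $H$ is smooth and even, vanishes at infinity, and solves $D^\alpha H=UH$. Since $\Lambda U(0)=\alpha$, the theorem just quoted gives $H=\alpha^{-1}H(0)\Lambda U$. This proves (i).

Next let $f=T_-^Gf$ with $|f|\lesssim\xi^{2-3\alpha}$. We claim that $f=0$. The formula $\hat H=i\sgn(\xi)|\xi|^{\alpha-1}f(|\xi|)$ defines an odd $H\in H^\infty$ with $H=I(UH)$. On odd functions $I$ acts through an operator $I_-$ on $(0,\infty)$, whose kernel $\mathsf c(\alpha)^{-1}(|x-y|^{\alpha-1}-(x+y)^{\alpha-1})$ is positive and symmetric. In particular $-U'=I_-(-UU')>0$ on $(0,\infty)$. Integrating the inequality $|H|\le I_-(U|H|)$ against $-UU'$ gives an equality, so $H$ does not change sign on $(0,\infty)$. This applies also to $H-aU'$, with $a$ chosen to make it orthogonal to $U'$. Hence $H=aU'$, and $f$ is a multiple of $\xi G$. As $2-3\alpha>1$, we get $f=0$.

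\emph{Step 3: an index count.} Let $a\in\Sigma_\pm\setminus\{d\}$ satisfy $k_\pm(a)>1$. Let $n_\pm(a)$ be the dimension of the kernel of $1-T^G_\pm$ on $E_a=L^2((0,\infty),\xi^{-2a-1}d\xi)$. In the variable $\log\xi$, and after removing the weight, $T_\pm^G$ is dominated by a convolution with a function in $L^1\cap L^q$ for some $q>1$. By repeated use of Young's inequality, the elements of the kernel are $O(\xi^a)$.

We have $t_\pm^G(\xi,\eta)\to q_\pm(\eta)$ as $\xi\to0$, and $t_\pm^G(\xi,\eta)\to0$ as $\xi\to\infty$. By \eqref{kernel} and Young's inequality, $T^G_\pm-1_{(0,1)}K_\pm$ is therefore a norm limit of Hilbert-Schmidt operators on $E_a$. The operator $1-1_{(0,1)}K_\pm$ is triangular. Its diagonal blocks are the identity and a Wiener-Hopf operator with symbol $1-k_\pm(a+it)$. By Krein's theorem \cite{Krein}, a Wiener-Hopf operator with integrable kernel and nonvanishing symbol is Fredholm, and its index is, up to sign, the winding number of the symbol. So $1-T_\pm^G$ has index $1$ or $-1$ on $E_a$.

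Since convolution with $\hat U$ is symmetric, $T_\pm^G$ is symmetric for the pairing $\int_0^\infty fg\,\xi^{-2d-1}d\xi$. This pairing puts $E_a$ and $E_{2d-a}$ in duality. Consequently
\begin{equation}\label{index}
|n_\pm(a)-n_\pm(2d-a)|=1 .
\end{equation}
Step 2 gives $n_-(2-3\alpha)=0$, hence $n_-(-1)=1$. By Step 1 the solutions in (ii) belong to $E_{-1}$, which proves (ii). If $A_0=0$, then $\Theta G$ belongs to both $E_{7d/8}$ and $E_{9d/8}$. By Step 1 and (i) it spans both kernels, which contradicts \eqref{index}.
\end{proof}

\section{The outer problem}\label{s:outer}

Fix $\vartheta\le\pi/8$ such that Lemma \ref{l:steady} holds on $S_{2\vartheta}$, and put $S=S_\vartheta$. Let $X$ be the real Banach space of holomorphic functions on $S$ with
\[
\|h\|=\sup_S\big(|h|+|\Theta h|+|\xi|^\gamma|h_-|\big)<\infty .
\]
The linearization of \eqref{geq} at $(g,\mu)=(1,0)$ is
\begin{equation}\label{outer}
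h-i\xi^{-\alpha}h'=2\B(h,1)+\mu\xi^{-\alpha}.
\end{equation}

\begin{lemma}\label{l:outer}
The only solution of \eqref{outer} in $X\times\R$ is $(0,0)$. The set $\mathcal O$ of those $A\in\C$ for which \eqref{outer} has a solution in $(\Omega_A+X)\times\R$ is a real subspace of dimension at most one.
\end{lemma}

\begin{proof}
Let $h\in\Omega_A+X$ solve \eqref{outer}, and put $P_\pm=\Theta h_\pm$. The even and odd parts of the equation are
\begin{equation}\label{system}
\xi^{-m}(P_--\mu\xi)=-(1-K_+)h_+,\qquad \xi^{-m}P_+=(1-K_-)h_- .
\end{equation}
Both right-hand sides are bounded. Hence, on a narrower sector,
\[
\begin{array}{lll}
P_+=O(|\xi|^m),&P_-=\mu\xi+O(|\xi|^m)&\text{for }|\xi|\le1,\\
P_+=\Theta\Omega_A+O(1),&P_-=O(|\xi|^{-\gamma})&\text{for }|\xi|\ge1 .
\end{array}
\]

\emph{Step 1: a difference equation.} Write $\tilde f(z)=\int_0^\infty\xi^{-z-1}f\,d\xi$. Suppose that $f$ is holomorphic on a sector, $O(|\xi|^{a_2})$ at $0$ and $O(|\xi|^{a_1})$ at infinity. Then $\tilde f$ is holomorphic for $a_1<\re z<a_2$. Rotating the ray of integration shows that $\tilde f$ decays exponentially as $|\im z|\to\infty$ in closed substrips. All the continuations below inherit this decay.

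The function $\tilde P_+$ is holomorphic for $d<\re z<m$, and for $0<\re z<m$ if $A=0$. By considering $P_--\mu\xi e^{-\xi}$, we see that $\tilde P_-$ extends to $-\gamma<\re z<m$ with at most a simple pole, at $z=1$. Applying $\Theta$ to the second equation of \eqref{system} gives
\begin{equation}\label{rel1}
z\tilde P_+(z+m)=(1-k_-(z))\tilde P_-(z),\qquad-\gamma<\re z<0 .
\end{equation}
Since $k_-(1)=1$ and $m<2-2\alpha$, the right-hand side is holomorphic for $-\gamma<\re z<m$. Thus \eqref{rel1} extends $\tilde P_+$ to $d<\re z<2m$, with at most a simple pole, at $z=m$. As $\gamma>3\alpha$, we may take $z=-3\alpha$ in \eqref{rel1} to get
\begin{equation}\label{zero}
\tilde P_+(1-2\alpha)=0 .
\end{equation}

Next consider $F=(1-K_+)P_+=-\Theta(\xi^{-m}(P_--\mu\xi))$. The first expression is $O(|\xi|^a)$ for $d<a<1-2\alpha$, and the second is $O(|\xi|^{-\alpha})$ at infinity. So $\tilde F$ is holomorphic for $-\alpha<\re z<1-2\alpha$. It equals $(1-k_+)\tilde P_+$ for $\re z>d$, and it equals $-z\tilde P_-(z+m)$ for $\re z<0$. Hence $\tilde P_+$ extends to $-\alpha<\re z<2m$, with at most simple poles at $z_\pm$ and $m$. Combining this with \eqref{rel1} at $z+m$, we find for $-\alpha<\re z<0$ that
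\begin{equation}\label{diff}
\begin{gathered}
z(z+m)\tilde P_+(z+2m)=-J(z)\tilde P_+(z),\\
J(z)=(1-k_+(z))(1-k_-(z+m)).
\end{gathered}
\end{equation}

\emph{Step 2: a Liouville argument.} Let $\mathcal C$ be the line $\re z=-\alpha/2$, oriented upwards. By Lemma \ref{l:symbol}, the two factors of $J$ do not vanish on $\mathcal C$ and have winding numbers $-1$ and $1$. So $J$ has a Lipschitz logarithm on $\mathcal C$ that tends to $0$ at both ends. On the strip $\mathcal D$ between $\mathcal C$ and $\mathcal C+2m$ define
\[
\Psi(z)=\frac1{4mi}\int_{\mathcal C}\log J(\zeta)\Big[\cot\frac{\pi(\zeta-z)}{2m}-\cot\frac{\pi(\zeta-m)}{2m}\Big]d\zeta .
\]
By the Plemelj formula, $\Psi$ is continuous on $\overline{\mathcal D}$ and $\Psi(z+2m)-\Psi(z)=\log J(z)$ on $\mathcal C$. Away from its poles, the bracket is bounded between the heights $0$ and $\im z$ and decays exponentially outside. Since $\log J\to0$, it follows that $\Psi(z)=o(|\im z|)$.

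Write $\mathsf s(z)=\sin\frac{\pi z}{2m}$ and set
\[
\Phi(z)=\tilde P_+(z)\,\frac{m^{z/m}e^{-\Psi(z)}}{\Gamma(1-z/m)}\,\frac{\mathsf s(z-z_+)\,\mathsf s(z-z_-)}{\mathsf s(z-1+2\alpha)} .
\]
By Step 1 and \eqref{zero}, $\Phi$ has no poles in $\overline{\mathcal D}$. By \eqref{diff}, $\Phi(z+2m)=\Phi(z)$ on $\mathcal C$. So $\Phi$ extends to an entire function of period $2m$. Stirling's formula and the exponential decay of $\tilde P_+$ give $\Phi(z)=o(e^{\pi|\im z|/m})$. All nonconstant Fourier modes of $\Phi$ therefore vanish, and $\Phi$ is constant.

Thus $\tilde P_+$ is a multiple of a fixed function, which has poles at $z_\pm$. Since $P_+$ is real on $(0,\infty)$ and determines $A$ linearly, $\dim_\R\mathcal O\le1$. If $A=0$, then $\tilde P_+$ is regular at $z_\pm$, so $P_+=0$. Then $P_-=0$ by \eqref{rel1}, and hence $\mu=0$. Finally, the constants $h_\pm$ vanish by \eqref{system}, because $k_\pm(0)\ne1$.
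\end{proof}

\section{Profiles for $0<\alpha<1/3$}\label{s:glue}

\subsection{The integral equation}
Let $r=\xi^m/m$, so that $\partial_r=\xi^{-\alpha}\partial_\xi$ and $S$ becomes $|\arg r|<m\vartheta$. For $F$ holomorphic on $S$ and of polynomial growth, define
\[
RF(r)=-i\int_0^{\infty e^{im\vartheta}}e^{it}F(r+t)\,dt .
\]
Then $R1=1$, $R$ commutes with $\partial_r$, and $(1-i\partial_r)RF=F$. So \eqref{geq} follows from
\begin{equation}\label{fixed}
g=R\big(\B(g,g)+\mu\xi^{-\alpha}g\big).
\end{equation}
On the path of integration, $|r+t|\ge\max(|r|,|t|)$ and $|e^{it}|=e^{-c|t|}$ with $c>0$. Hence
\begin{equation}\label{R}
|RF|+|\Theta RF|+|\xi|^m|RF-F|\lesssim\int_0^\infty e^{-ct}\sup_{|r'|\ge\max(|r|,t)}(|F|+|\Theta F|)(r')\,dt .
\end{equation}
We also have $2\B(f,g)_-=T_-^{g_+}f_-+T_-^{f_+}g_-$ and $-\gamma\in\Sigma_-$. Therefore \eqref{R} and \eqref{kernel} give
\begin{equation}\label{bounds}
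\|RF\|+\|R(\xi^{-\alpha}F)\|\lesssim\|F\|,\qquad\|\B(f,g)\|\lesssim\|f\|\|g\| .
\end{equation}
Applying \eqref{R} to $(R-1)F=iR(\xi^{-m}\Theta F)$, and using $m-\gamma=d+\alpha$, we obtain
\begin{equation}\label{R-1}
\|(R-1)F\|\lesssim\sup_S|\xi|^{-a}(|\Theta F|+|\Theta^2F|),\qquad d\le a\le d+\alpha .
\end{equation}

Put $G_\lambda(\xi)=G(\lambda\xi)$ for small $\lambda>0$, and $\epsilon=\min(\alpha,d/4)$. By \eqref{Gexp} and \eqref{R-1},
\begin{equation}\label{error}
(R-1)G_\lambda=\lambda^d(R-1)\Omega_{A_0\lambda^{i\omega}}+O_X(\lambda^{d+\epsilon}).
\end{equation}
By Lemmas \ref{l:inner} and \ref{l:outer} we can fix $A_1\in\C\setminus\mathcal O$ with $|A_1|=|A_0|$. Let $Z=(R-1)\Omega_{A_1}\in X$. Fix also $\xi_*>0$ with $G(\xi_*)G'(\xi_*)\ne0$. Define $\mathcal L_\lambda:X\times\R^2\to X\times\C$ by
\[
\mathcal L_\lambda(h,\mu,\sigma)=\Big(h-R\big(2\B(h,G_\lambda)+\mu\xi^{-\alpha}G_\lambda\big)+\sigma Z,\ \ h(\xi_*/\lambda)\Big).
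\]
This operator is norm continuous in $\lambda>0$.

\subsection{Uniform invertibility}

\begin{lemma}\label{l:inv}
For small $\lambda$, $\mathcal L_\lambda$ is invertible, and $\mathcal L_\lambda^{-1}$ is bounded on $X\times\{0\}$ uniformly in $\lambda$.
\end{lemma}

\begin{proof}
We first prove the a priori bound. If it fails, there are $\lambda_n\to0$ and $(h_n,\mu_n,\sigma_n)$ of norm one such that $h_n(\xi_*/\lambda_n)=0$ and
\begin{equation}\label{hn}
h_n=R(F_n+\mu_n\xi^{-\alpha}G_{\lambda_n})-\sigma_nZ+o_X(1),\qquad F_n=2\B(h_n,G_{\lambda_n}).
\end{equation}
We pass to subsequences freely, using Montel's theorem.

\emph{Step 1: frequencies of order one.} Let $(h,\mu,\sigma)$ be a limit, with $h_n\to h\in X$ locally uniformly. By dominated convergence, $h=R(2\B(h,1)+\mu\xi^{-\alpha})-\sigma Z$. Since $2\B(\Omega_{A_1},1)=\Omega_{A_1}$, the pair $(h-\sigma\Omega_{A_1},\mu)$ solves \eqref{outer}. As $A_1\notin\mathcal O$, we get $\sigma=0$. Lemma \ref{l:outer} then gives $h=0$ and $\mu=0$. In particular \eqref{hn} reduces to $h_n=RF_n+o_X(1)$.

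\emph{Step 2: large frequencies.} Let $x_n\to\infty$. Let $f_+$ and $f_-$ be locally uniform limits of $h_{n,+}(x_n\,\cdot)$ and $x_n^\gamma h_{n,-}(x_n\,\cdot)$. Then $|f_+|\le1$ and $|f_-|\le|\xi|^{-\gamma}$. We claim that $f_\pm=0$.

By \eqref{R}, $|RF_n-F_n|\lesssim|\xi|^{-m}$, which is negligible because $m>\gamma$. We pass to the limit using \eqref{kernel}. There are three cases.

(I) If $\lambda_nx_n\to0$, then $f_\pm=K_\pm f_\pm$, and $f_\pm=0$ by Lemma \ref{l:conv}(i).

(II) If $\lambda_nx_n\to\infty$, the kernels tend to zero, so $f_\pm=0$.

(III) Otherwise we may assume $x_n=1/\lambda_n$. Then $f_\pm=T_\pm^Gf_\pm$ and $f_\pm(\xi_*)=0$. Lemma \ref{l:inner} and the choice of $\xi_*$ give $f_\pm=0$.

\emph{Step 3: convergence in norm.} We claim that for every $a>0$,
\begin{equation}\label{Fn}
\sup_{|\xi|\ge a}\big(|F_n|+|\Theta F_n|+|\xi|^\gamma|F_{n,-}|\big)\to0 .
\end{equation}
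Take any $\xi_n\in S$ with $x_n=|\xi_n|\ge a$. By Steps 1 and 2, the functions
\[
h_{n,\pm}(x_n\xi),\qquad(\Theta h_{n,\pm})(x_n\xi),\qquad(x_n\xi)^\gamma h_{n,-}(x_n\xi)
\]
tend to $0$ locally uniformly, and they are bounded on $S$. The numbers $F_n(\xi_n)$, $\Theta F_n(\xi_n)$ and $\xi_n^\gamma F_{n,-}(\xi_n)$ are sums of integrals of these functions along the ray through $\xi_n$, against the kernels
\[
t_\pm^{G}(\lambda_n\xi_n,\eta),\qquad t_\pm^{\Theta G}(\lambda_n\xi_n,\eta),\qquad\eta^{-\gamma}t_-^G(\lambda_n\xi_n,\eta).
\]
We may assume that $\lambda_n\xi_n$ converges in $\overline S\cup\{\infty\}$. Then these kernels converge in $L^1$ by \eqref{kernel}, and Lemma \ref{l:weak} proves \eqref{Fn}. Since $F_n$ is bounded in $X$, \eqref{Fn} and \eqref{R} give $\|RF_n\|\to0$. Hence $(h_n,\mu_n,\sigma_n)\to0$, a contradiction.

\emph{Step 4: surjectivity.} Fix $\lambda$, and let $h_n$ be bounded in $X$ with $h_n\to0$ locally uniformly. Then \eqref{Fn} holds for $F_n=2\B(h_n,G_\lambda)$: for bounded $x_n$ the argument is unchanged, and for $x_n\to\infty$ the kernels tend to $0$ in $L^1$. So $h\mapsto R\B(h,G_\lambda)$ is compact on $X$, and $\mathcal L_\lambda$ is Fredholm of index zero. Being injective, it is invertible.
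\end{proof}

\subsection{Proof of Theorem \ref{profiles}(I)}
Consider the equation
\[
\mathcal L_\lambda(h,\mu,\sigma)=\Big((R-1)G_\lambda+R\big(\B(h,h)+\mu\xi^{-\alpha}h\big),\ 0\Big).
\]
By Lemma \ref{l:inv}, \eqref{bounds}, \eqref{error} and the contraction principle, it has for every small $\lambda$ a solution of size $O(\lambda^d)$, which depends continuously on $\lambda$. When $\sigma(\lambda)=0$, the function $g=G_\lambda+h$ solves \eqref{fixed}.

Since $\omega>0$, each of the equations $A_0\lambda^{i\omega}=\pm A_1$ has arbitrarily small solutions $\lambda$. For such $\lambda$, the right-hand side above equals $\mathcal L_\lambda(0,0,\pm\lambda^d)+(O_X(\lambda^{d+\epsilon}),0)$ by \eqref{error}. Therefore
\[
\sigma(\lambda)=\pm\lambda^d+O(\lambda^{d+\epsilon}).
\]
By the intermediate value theorem, $\sigma$ vanishes along a sequence $\lambda_n\to0$.

Let $g$ be the solution at $\lambda=\lambda_n$, and put $M(x)=\sup_{|\xi|\ge x}|g|$. By \eqref{fixed} and \eqref{decay},
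\[
M(x)\le CM(x/2)\Big(\int b(\eta)M(x|\eta|)\,d\eta+|\mu|x^{-\alpha}\Big).
\]
Thus $M(\infty)\le CM(\infty)^2$, while $M(\infty)\le\|h\|\lesssim\lambda_n^d$. For large $n$ it follows that $M(\infty)=0$, and then that $M$ is rapidly decreasing. So $g$ defines a profile $V_n$. As $n\to\infty$, we have $\mu\to0$, and $g\to1$ boundedly and pointwise. Hence $V_n\to c_*|y|^{-\alpha}$ in distributions, and in particular infinitely many of the $V_n$ are distinct. \qed

\section{Profiles for $\alpha$ close to $1/2$}\label{s:half}

In this section $\alpha\in[2/5,1/2]$, and constants are uniform in $\alpha$. Put
\[
V(y)=\lambda^{-\alpha}W\big((y+\lambda^{-\alpha})/\lambda\big),\qquad\beta=\lambda^m,\qquad\hat W=|\xi|^{\alpha-1}g .
\]
Then \eqref{profile} reads $\beta\Lambda W+WW'=D^\alpha W'+W'$, that is,
\begin{equation}\label{geq2}
g-\frac{i\beta}{1+\xi^\alpha}g'=\mathcal N_\alpha(g,g),
\end{equation}
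where
\[
\mathcal N_\alpha(f,g)=\frac{\xi^\alpha}{2(1+\xi^\alpha)}\int_\R|\eta|^{\alpha-1}|1-\eta|^{\alpha-1}f(\xi\eta)g(\xi(1-\eta))\,d\eta .
\]

\subsection{The solitary wave}
By \cite{FL,FLS}, the equation $D^{1/2}Q+Q=\frac12Q^2$ has an even positive solution $Q\in L^1\cap H^{3/2}$ such that the kernel of $D^{1/2}+1-Q$ in $L^2$ is spanned by $Q'$. The equation then gives $Q\in H^\infty$, and shows that $\hat Q$ is continuous and rapidly decreasing.

For $a>0$, the function $f_a(\xi)=a\hat Q(a\xi)$ solves $f=\frac12(1+a^{1/2}|\xi|^{1/2})^{-1}f*f$. Consider this equation in the space of even continuous complex functions that are $O(\langle\xi\rangle^{-4})$. Its linearization at $f_1$ is injective and has the form identity plus compact. By the analytic implicit function theorem, $f_a$ extends holomorphically to complex $a$ near $1$. Hence, for some $\vartheta\le\pi/8$, $\hat Q$ extends holomorphically from $(0,\infty)$ to $S_{2\vartheta}$, where it is $O(\langle\xi\rangle^{-4})$ and tends to $\hat Q(0)>0$ at the origin.

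Put $S=S_\vartheta$, $g_0=\xi^{1/2}\hat Q$ and $Z_0=i\xi g_0$. Then $g_0=\mathcal N_{1/2}(g_0,g_0)$.

\subsection{Reduction to a scalar equation}
Let $X_0$ be the real Banach space of functions that are continuous on $\overline S$, holomorphic on $S$, and $o(|\xi|^{-2})$ at infinity, with norm $\|g\|_0=\sup\langle\xi\rangle^2|g|$. Splitting the integral at $\eta=1/2$ gives
\begin{equation}\label{Nbound}
|\mathcal N_\alpha(f,g)|+|\partial_\alpha\mathcal N_\alpha(f,g)|\lesssim\min(|\xi|^{1/3},|\xi|^{-7/3})\|f\|_0\|g\|_0 .
\end{equation}
By this bound and Lemma \ref{l:weak}, $h\mapsto\mathcal N_{1/2}(g_0,h)$ is compact on $X_0$.

If $h=2\mathcal N_{1/2}(g_0,h)$, then $|\xi|^{-1/2}h\in L^2(\R)$ by \eqref{Nbound}, so $h\in\R Z_0$. The functional
\[
\ell(F)=\im\int_0^\infty(1+\xi^{1/2})g_0F\,d\xi
\]
vanishes on the range of $1-2\mathcal N_{1/2}(g_0,\cdot)$, because the range of $D^{1/2}+1-Q$ is orthogonal to $Q'$. Also $\ell(Z_0)>0$. Therefore
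\begin{equation}\label{LS}
(h,\sigma)\mapsto\big(h-2\mathcal N_{1/2}(g_0,h)-\sigma Z_0,\ \ell(h)\big)
\end{equation}
is invertible on $X_0\times\R$.

Now let $r(\xi)=\xi+\xi^m/m$. Put $R_{\alpha,0}=1$ and, for $0<\beta\le1$,
\[
R_{\alpha,\beta}F(\xi)=-\frac i\beta\int_\xi^{\xi+\infty e^{i\vartheta}}e^{i(r(\zeta)-r(\xi))/\beta}F(\zeta)r'(\zeta)\,d\zeta .
\]
This is a right inverse of the operator on the left of \eqref{geq2}, and it fixes constants. On the ray of integration we have $|\zeta|\ge|\xi|$, $|r'(\zeta)|\ge1$ and $\arg(r'(\zeta)e^{i\vartheta})\in[\vartheta/2,3\vartheta/2]$. Parametrizing by the arclength of $r/\beta$, we get for every constant $a$
\begin{equation}\label{Rbeta}
|R_{\alpha,\beta}F(\xi)-a|\le\int_0^\infty e^{-cl}\sup_{0\le t\le\beta l}|F(\xi+te^{i\vartheta})-a|\,dl .
\end{equation}
Taking $a=0$ shows that $R_{\alpha,\beta}$ is uniformly bounded on $X_0$. Taking $a=F(\xi)$ shows that it tends strongly to $1$ as $\beta\to0$, uniformly in $\alpha$, and that $\|R_{\alpha,\beta}g_0-g_0\|_0\lesssim\beta^{1/2}$. It is also strongly continuous in $(\alpha,\beta)$ for $\beta>0$.

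Consider the system
\begin{equation}\label{reduced}
g=R_{\alpha,\beta}\big(\mathcal N_\alpha(g,g)+\sigma Z_0\big),\qquad\ell(g)=0 .
\end{equation}
By the compactness noted above, its derivative in $(g,\sigma)$ converges in operator norm to \eqref{LS} as $(g,\alpha,\beta)\to(g_0,1/2,0)$. The contraction principle therefore gives a solution $(g,\sigma)$ near $(g_0,0)$ for all $\alpha\le1/2$ close to $1/2$ and all small $\beta\ge0$. This solution is continuous in $(\alpha,\beta)$. When $\alpha=1/2$ it satisfies $\|g-g_0\|_0+|\sigma|\lesssim\beta^{1/2}$.

\subsection{Proof of Theorem \ref{profiles}(II)}
For $\beta>0$, $g$ solves \eqref{geq2} with $\sigma Z_0$ added on the right. Multiply this equation by $\xi^{2\alpha-1}(1+\xi^\alpha)\bar g$, integrate over $(0,\infty)$, and take imaginary parts. The cubic term is a multiple of $\int W^2W'=0$. Hence
\begin{equation}\label{mass}
\sigma\int_0^\infty\xi^{2\alpha}(1+\xi^\alpha)g_0\re g\,d\xi=-\frac\beta2\mathcal M,\qquad
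\mathcal M=\int_0^\infty\xi^{2\alpha-1}(|g|^2)'\,d\xi .
\end{equation}
The integral on the left is positive, since $g$ is close to $g_0$.

If $\alpha=1/2$, then $\mathcal M=-|g(0)|^2$. By \eqref{Nbound} and \eqref{Rbeta},
\[
g(0)=R_{1/2,\beta}g_0(0)+O(\beta^{5/6})=\beta^{1/2}\big(e^{i\pi/4}\Gamma(3/2)\hat Q(0)+o(1)\big).
\]
So $\sigma(1/2,\beta_0)>0$ for some small $\beta_0>0$. By continuity there is $\alpha_0<1/2$ such that $\sigma(\alpha,\beta_0)>0$ for $\alpha_0<\alpha<1/2$.

Fix such an $\alpha$. By \eqref{Nbound} and \eqref{Rbeta}, $|g(\xi)|\lesssim(\xi+\beta)^{1/3}$. The differential equation then gives $|g'|\lesssim\beta^{-2/3}$ on $(0,\beta)$. Hence $\big||g(\xi)|^2-|g(0)|^2\big|\lesssim\min(\xi^{2/3},1)$, uniformly in $\beta$. Integration by parts gives
\[
\mathcal M=(1-2\alpha)\int_0^\infty\xi^{2\alpha-2}\big(|g(\xi)|^2-|g(0)|^2\big)\,d\xi .
\]
As $\beta\to0$, $g$ converges to a nonzero function that vanishes at $0$. By dominated convergence, $\mathcal M$ has a positive limit. So $\sigma(\alpha,\beta)<0$ for small $\beta>0$, and $\sigma(\alpha,\beta)=0$ for some $\beta\in(0,\beta_0)$.

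For this $\beta$, a bound $g=O(\langle\xi\rangle^{-n})$ with $n\ge2$ improves through \eqref{reduced} to $O(\langle\xi\rangle^{-n-\alpha})$. Thus $g$ is rapidly decreasing and defines a profile. \qed

\section{Proof of Theorem \ref{main}}\label{s:proof}

Let $0<\alpha<1/2$ and let $V$ be any profile. If $v$ solves \eqref{ss}, then $w=v-V$ solves
\begin{equation}\label{weq}
w_s=\mathcal Aw-\iota\,ww_y+F,\qquad\mathcal Aw=-\Lambda w+D^\alpha w_y-(Vw)_y,
\end{equation}
with $\iota=1$ and $F=(L_s-D^\alpha)v_y$. By \eqref{symbol},
\begin{equation}\label{force}
\|F\|_{Y^4}\lesssim e^{-s}\|v\|_{Y^4},\qquad s\ge0 .
\end{equation}
We also use \eqref{weq} with $\iota=0$ and $F=0$. The solutions considered belong to every $Y^k$. Identities involving $\Lambda$ are justified by undoing the dilation.

\subsection{An energy estimate}
The plain $\dot H^k$ energy contains a term $\int V'(\partial_y^kw)^2$, which is neither small nor of lower order. We use the dispersion to cancel it.

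\begin{lemma}\label{l:energy}
For $k=3,4$ there are a quadratic form $\mathcal E_k\sim\|\cdot\|_{Y^k}^2$ and a constant $c_1>0$ such that solutions of \eqref{weq} satisfy
\[
\frac d{ds}\mathcal E_k(w)\le-2c_1\mathcal E_k(w)+C\big(\|(Vw)_y\|_{H^1}^2+\iota\|w\|_{Y^k}^3+\|F\|_{Y^k}^2\big).
\]
\end{lemma}

\begin{proof}
Put $f=\partial_y^kw$, $a=V+\iota w$ and $\mathcal R=\iota\|w\|_{Y^k}^2+\|F\|_{Y^k}$. Then
\[
f_s=-(\Lambda+k)f+D^\alpha f_y-af_y-(k+1)V'f+F_1,\qquad\|F_1\|_{L^2}\lesssim\|w\|_{Y^{k-1}}+\mathcal R .
\]
Let $\J=\langle D\rangle^{-\alpha/2}$. We write $\mathrm{Err}$ for any quantity bounded by
\[
C\|w\|_{Y^k}\big(\|\J f\|_{L^2}+\|w\|_{Y^{k-1}}+\mathcal R\big).
\]
Integration by parts gives
\begin{equation}\label{e1}
\frac12\frac d{ds}\int f^2=-\Big(k+\alpha-\frac12\Big)\int f^2-\Big(k+\frac12\Big)\int V'f^2+\mathrm{Err}.
\end{equation}
We claim that
\begin{equation}\label{e2}
\frac12\frac d{ds}\int V(\J f)^2=-\frac m2\int V'f^2+\mathrm{Err}.
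\end{equation}
The dispersive term contributes $-\frac12\int f\,\J[D^\alpha\partial_y,V]\J f$. Considering the cases $|\xi-\eta|\le\langle\eta\rangle/2$ and $|\xi-\eta|>\langle\eta\rangle/2$ separately, we find
\[
\bigg|\frac{\xi|\xi|^\alpha-\eta|\eta|^\alpha}{\langle\xi\rangle^{\alpha/2}\langle\eta\rangle^{\alpha/2}}-m(\xi-\eta)\bigg|\lesssim\frac{\langle\xi-\eta\rangle^3}{\langle\eta\rangle}.
\]
As $\langle\xi\rangle^3\hat V\in L^1$, the operator $\J[D^\alpha\partial_y,V]\J-mV'$ maps $H^{-1}$ to $L^2$. This yields the main term of \eqref{e2}.

The term $\Lambda f$ contributes $O(\|\J f\|_{L^2}^2)$, because $(yV)'$ is bounded and $[\J,\Lambda]$ is a multiplier of size $O(\langle\xi\rangle^{-\alpha/2})$. For the transport term we use $|\eta|\,|\langle\xi\rangle^{-\alpha/2}-\langle\eta\rangle^{-\alpha/2}|\lesssim|\xi-\eta|$, which gives $\|[\J,a]f_y\|_{L^2}\lesssim\|\widehat{a_y}\|_{L^1}\|f\|_{L^2}$. What remains of that term is $\frac12\int(Va)_y(\J f)^2$. These contributions, and those of the other terms, are of type $\mathrm{Err}$. This proves \eqref{e2}.

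By interpolation, $\|\J f\|_{L^2}+\|w\|_{Y^{k-1}}\le\varepsilon\|f\|_{L^2}+C_\varepsilon\|w\|_{\dot H^\nu}$. So \eqref{e1} and \eqref{e2} give
\[
\frac12\frac d{ds}\int\Big(f^2-\frac{2k+1}mV(\J f)^2\Big)\le-\|f\|_{L^2}^2+C\|w\|_{\dot H^\nu}^2+C\|w\|_{Y^k}\mathcal R .
\]
Since $\alpha+\nu-\frac12=\frac\alpha2$, we also have
\[
\frac12\frac d{ds}\|w\|_{\dot H^\nu}^2\le-\frac\alpha4\|w\|_{\dot H^\nu}^2+C\|(Vw)_y\|_{H^1}^2+C\|w\|_{Y^k}\mathcal R .
\]
We take for $\mathcal E_k$ the corrected energy plus a large multiple of $\|w\|_{\dot H^\nu}^2$.
\end{proof}

\subsection{The linearized flow}
In the variables $(x,t)$, the equation $w_s=\mathcal Aw$ is a linear transport equation with smooth bounded coefficients plus a skew-adjoint multiplier. It is therefore well-posed in $H^\infty$. By Lemma \ref{l:energy} and density, it defines a strongly continuous semigroup $e^{s\mathcal A}$ on $Y^3$, and
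\[
\mathcal E_3(e^{s\mathcal A}w)\le e^{-2c_1s}\mathcal E_3(w)+C\int_0^s\|(Ve^{s'\mathcal A}w)_y\|_{H^1}^2\,ds' .
\]
The map $w\mapsto(Vw)_y$ is compact from $Y^3$ to $H^1$, because $V\to0$ at infinity and $V'\in H^\infty$. So the last integral tends to $0$ along weakly null sequences. It follows that the essential norm of $e^{s\mathcal A}$, measured with $\mathcal E_3$, is at most $e^{-c_1s}$.

We apply the structure theorem for quasi-compact semigroups \cite[Theorem V.3.1]{EN}. For $\delta<c_1$, it says that the spectrum of $\mathcal A$ in $\re z\ge-\delta$ consists of finitely many eigenvalues of finite algebraic multiplicity, and that the growth bound on the complementary invariant subspace is less than $-\delta$. Choose $0<\delta<\min(c_1,1)$ such that no eigenvalue has real part $-\delta$. We obtain a real projection $\Pi$ of finite rank commuting with the semigroup, numbers $\delta_1<\delta<\delta_2$, and an inner product on $\Pi Y^3$ with norm $|\cdot|$, such that
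\begin{equation}\label{split}
\|e^{s\mathcal A}(1-\Pi)\|_{Y^3\to Y^3}\lesssim e^{-\delta_2s},\qquad\langle\mathcal Aa,a\rangle\ge-\delta_1|a|^2\quad\text{for }a\in\Pi Y^3 .
\end{equation}

\subsection{Choice of the initial data}
By density, there is a finite dimensional space $\mathcal V\subset C_c^\infty$ that $\Pi$ maps isomorphically onto $\Pi Y^3$. For a small $\varepsilon>0$, choose $V_\varepsilon\in C_c^\infty$ with $\|V_\varepsilon-V\|_{Y^4}\le\varepsilon$. Let $T_*$ be so small that $s_0=-\log\rho(0)$ satisfies $e^{-s_0}\le\varepsilon^2$.

For $a\in\Pi Y^3$ with $|a|\le1$, let $v(s_0)$ be the element of $V_\varepsilon+\mathcal V$ for which $\Pi w(s_0)=\varepsilon a$. Then $\|w(s_0)\|_{Y^4}\lesssim\varepsilon$. Put $\theta(s)=\varepsilon e^{-\delta(s-s_0)}$, and make the bootstrap assumptions
\begin{equation}\label{boot}
|\Pi w(s)|\le\theta(s),\qquad\|w(s)\|_{Y^4}\le M\theta(s),
\end{equation}
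where $M\ge1$ and $M^3\varepsilon\le1$. The constants below do not depend on $M$, $\varepsilon$ or $s_0$.

Under \eqref{boot}, estimate \eqref{force} gives $\|ww_y\|_{Y^3}+\|F\|_{Y^4}\lesssim M^2\varepsilon\theta$. Duhamel's formula and \eqref{split} then yield $\|w\|_{Y^3}\lesssim\theta$. Inserting this into Lemma \ref{l:energy}, we find
\[
\frac d{ds}\mathcal E_4(w)\le-2c_1\mathcal E_4(w)+C\theta^2 .
\]
As $\delta<c_1$, it follows that $\|w\|_{Y^4}\le C_1\theta$. With $M=2C_1$, the second inequality in \eqref{boot} is never saturated. The solution therefore exists as long as the first one holds.

At a time when $|\Pi w|=\theta$, \eqref{split} gives
\[
\frac12\frac d{ds}\frac{|\Pi w|^2}{\theta^2}\ge\delta-\delta_1-CM^2\varepsilon>0,
\]
once $\varepsilon$ is fixed small enough. Suppose that $|\Pi w|$ reaches $\theta$ for every $a$. Then the first such time $s_a$ depends continuously on $a$, and $a\mapsto\Pi w(s_a)/\theta(s_a)$ is a retraction of the unit ball onto its boundary. This contradicts Brouwer's theorem. (If $\Pi=0$, this step is not needed.) So for some $a$, \eqref{boot} holds for all $s\ge s_0$.

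\subsection{Conclusion}
The corresponding solution $u$ belongs to $C([0,T_*),H^\infty)$, and $u_0=e^{\alpha s_0}v(e^{s_0}\cdot,s_0)\in C_c^\infty$. Since $M\varepsilon\le1$, \eqref{boot} gives (I). Statements (II) and (III) follow from (I) and the embedding $Y^4\subset W^{1,\infty}$. Finally, $v(s_0)$ lies in a bounded subset of $V_\varepsilon+\mathcal V$ that does not depend on $s_0$. Hence $\|u_0\|_{H^a}\lesssim e^{-(1/2-\alpha-a)s_0}$ for $a\ge0$, which gives (IV). Together with Theorem \ref{profiles}, this proves Theorem \ref{main}. \qed

\appendix
\section{Proof of Lemma \ref{l:steady}}

The existence of $U$ and the limit of $|x|^\alpha U$ are the one-dimensional case of results in \cite{ACGW}. We give a direct proof along the same lines, and add the analyticity and the expansion that we need.

\emph{Step 1: existence.} Let $\chi=1_{[-1,1]}$ and $n\ge1$. Consider the continuous even functions $w$ on $[-1,1]$ that are nonincreasing in $|x|$ and satisfy $0\le w\le n$. The map
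\[
w\mapsto n\,\frac{I(\chi(1+w)^2)}{I(\chi(1+w)^2)(0)}
\]
sends this convex set continuously into a compact subset of itself. By Schauder's theorem it has a fixed point $w$. A suitable multiple $v$ of $1+w$ then solves
\[
v=\frac{v(0)}{n+1}+\frac12I(\chi v^2).
\]
Evaluating at $0$ gives $v(0)\gtrsim1$. Monotonicity gives $v(x)\gtrsim|x|^\alpha v(x)^2$, so $v\lesssim|x|^{-\alpha}$ on $[-1,1]$.

Put $X_n=v(0)^{1/\alpha}$ and $U_n(x)=v(x/X_n)/v(0)$. Then $U_n=\frac1{n+1}+\frac12I(1_{|x|<X_n}U_n^2)$, and we use this formula to extend $U_n$ to $\R$. Since $1_{|x|<X_n}U_n^2\lesssim\langle x\rangle^{-2\alpha}$, a subsequence converges locally uniformly to a symmetric nonincreasing $U$ with
\[
U=\tfrac12I(1_{|x|<X}U^2),\qquad U(0)=1,\qquad0<U\lesssim\langle x\rangle^{-\alpha},\qquad X\in(0,\infty].
\]

Suppose that $X<\infty$. Then $f=\frac121_{|x|<X}U^2$ has compact support and bounded variation. So $U=If$ is locally absolutely continuous, and $xU'=I(x\,df)+\alpha U$. Pairing with $f$ gives $2\int fxU'=(\alpha-1)\int fU$, that is,
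\[
\frac13XU(X)^3=\frac{3\alpha-1}{12}\int_{-X}^XU^3<0 .
\]
This is impossible, so $X=\infty$.

\emph{Step 2: analyticity.} Write $U(x)=c_*|x|^{-\alpha}\phi(1/|x|)$. Substituting $y=x/\eta$ in the integral defining $I(U^2)(x)$ gives
\[
\phi=\tfrac12K_+(\phi^2),\qquad0<\phi(\zeta)\lesssim\langle\zeta\rangle^{-\alpha}.
\]
In the variable $\tau=\log\zeta$ this reads $\phi=\kappa*\phi^2$, where $\kappa$ is a probability density with exponentially decaying tails.

Let $B_0=\|\phi\|_{L^\infty}$ and $B_1=B_0+4B_0^2$. Let $\kappa_2$ be a Gaussian mollification of $\kappa$ such that $\kappa_1=\kappa-\kappa_2$ satisfies $\|\kappa_1\|_{L^1}\le1/(4B_1)$. The function $F=\kappa_2*\phi^2$ is entire, and $|F|\le2B_0^2$ on a thin strip around $\R$. The map $\psi\mapsto\kappa_1*\psi^2+F$ is a contraction of the ball of radius $B_1$, both in $L^\infty(\R)$ and in the space of bounded holomorphic functions on that strip. Hence $\phi$ extends to a bounded holomorphic function on the strip.

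\emph{Step 3: the limit as $\tau\to-\infty$.} Put $E(\tau)=e^{-|\tau|}$. By Plancherel's theorem and Lemma \ref{l:symbol}(i),
\[
\|E*f'\|_{L^2}^2\lesssim\int f\,(\kappa*f)'\,d\tau\qquad\text{for real }f\in H^1 .
\]
Let $\chi_0$ be smooth and nondecreasing, equal to $0$ for $\tau\le0$ and to $1$ for $\tau\ge1$. Take $f=\chi_T\phi^2$ with $\chi_T=\chi_0(\cdot+T)$. As $\phi$ and $\phi'$ are bounded, $(\kappa*f)'=\chi_T\phi'+O(e^{-c|\tau+T|})$. Since $\int\chi_T^2\phi^2\phi'\le0$, we obtain
\begin{equation}\label{diss}
\|E*(\chi_T\phi^2)'\|_{L^2}^2\lesssim\int e^{-c|\tau+T|}\phi^2\,d\tau .
\end{equation}
By Fatou's lemma $E*(\phi^2)'\in L^2$. Being uniformly continuous, this function tends to $0$ at $-\infty$. Every locally uniform limit of translates $\phi(\cdot-T_n)$ with $T_n\to\infty$ is therefore a constant, and by the equation this constant is $0$ or $1$. If it were $0$, then \eqref{diss} would give $E*(\phi^2)'=0$, so $\phi$ would be constant, which is false. Hence $\phi(\zeta)\to1$ as $\zeta\to0$.

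\emph{Step 4: the expansion.} The function $\psi=\phi-1$ solves $(1-K_+)\psi=\frac12K_+(\psi^2)$. By Lemma \ref{l:conv}, the operator $\mathcal G=\frac12(1-K_+)^{-1}K_+$ is bounded on $L^\infty$ and on its subspace $L^\infty\cap\zeta^{3d/4}L^\infty$. Write
\[
\psi=\mathcal G\big((1_{\zeta<a}\psi)\,\psi\big)+\mathcal G(1_{\zeta\ge a}\psi^2).
\]
For small $a$ the coefficient $1_{\zeta<a}\psi$ is small, so the Neumann series converges in both spaces. Thus $\psi=O(\zeta^{3d/4})$.

Now Lemma \ref{l:conv}(i) provides a solution $\psi_1=O(\zeta^{3d/2})$ of $(1-K_+)\psi_1=\frac12K_+(\psi^2)$. By Lemma \ref{l:conv}(ii), $\psi-\psi_1=\Omega_A$ for some $A$. Apply the two-constants theorem on half-discs in the $\tau$-plane. It shows that on a sufficiently narrow sector $S_{2\vartheta_1}$,
\[
\phi=1+\Omega_A+O(|\zeta|^{5d/4}),\qquad\text{and}\qquad\phi\to0\ \text{ as }|\zeta|\to\infty .
\]

\emph{Step 5: the Fourier transform.} For $\xi>0$ we have $\hat U(\xi)=\frac1\pi\int_0^\infty U(x)\cos(x\xi)\,dx$. As $U$ is monotone, the partial integrals are $O(\xi^{\alpha-1})$ uniformly. Rotating the contours, we get $\hat U=c_0|\xi|^{\alpha-1}G$ with
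\[
G(\xi)=\frac{\mathsf c(\alpha)}{2\pi}\sum_\pm\int_0^{\infty e^{\pm i\vartheta_1}}t^{-\alpha}e^{\pm it}\phi(\xi/t)\,dt .
\]
This formula extends $G$ to a bounded holomorphic function on $S_{\vartheta_1}$ that tends to $0$ at infinity. It sends $1$ to $1$, $\zeta^{z_\pm}$ to multiples of $\xi^{z_\pm}$, and $O(|\zeta|^{5d/4})$ to $O(|\xi|^{5d/4})$. This proves \eqref{Gexp}.

Since $\hat U\in L^1+L^2$, the equation $U=\frac12I(U^2)$ transforms into $G=\B(G,G)$. Finally, \eqref{decay} shows that $G$ is rapidly decreasing, so $U$ is smooth. \qed

\begin{thebibliography}{99}

\bibitem{ABFS} L. Abdelouhab, J. L. Bona, M. Felland and J.-C. Saut, \emph{Nonlocal models for nonlinear, dispersive waves}, Phys. D 40 (1989).

\bibitem{AC} J. Aguilar and J. M. Combes, \emph{A class of analytic perturbations for one-body Schr\"odinger Hamiltonians}, Comm. Math. Phys. 22 (1971).

\bibitem{ACGW} W. Ao, H. Chan, M. d. M. Gonz\'alez and J. Wei, \emph{Bound state solutions for the supercritical fractional Schr\"odinger equation}, arXiv:1805.02915.

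\bibitem{BQ} C. J. Budd and Y.-W. Qi, \emph{The existence of bounded solutions of a semilinear elliptic equation}, J. Differential Equations 82 (1989).

\bibitem{CCG} A. Castro, D. C\'ordoba and F. Gancedo, \emph{Singularity formations for a surface wave model}, Nonlinearity 23 (2010).

\bibitem{CRS} C. Collot, P. Rapha\"el and J. Szeftel, \emph{On the stability of type I blow up for the energy super critical heat equation}, Mem. Amer. Math. Soc. 260 (2019).

\bibitem{Doi} S. Doi, \emph{On the Cauchy problem for Schr\"odinger type equations and the regularity of solutions}, J. Math. Kyoto Univ. 34 (1994).

\bibitem{EN} K.-J. Engel and R. Nagel, \emph{One-parameter semigroups for linear evolution equations}, Springer, 2000.

\bibitem{FL} R. L. Frank and E. Lenzmann, \emph{Uniqueness of non-linear ground states for fractional Laplacians in $\R$}, Acta Math. 210 (2013).

\bibitem{FLS} R. L. Frank, E. Lenzmann and L. Silvestre, \emph{Uniqueness of radial solutions for the fractional Laplacian}, Comm. Pure Appl. Math. 69 (2016); arXiv:1302.2652.

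\bibitem{Hur} V. M. Hur, \emph{Wave breaking in the Whitham equation}, Adv. Math. 317 (2017).

\bibitem{Kim} J. Kim, \emph{Self-similar blow up for energy supercritical semilinear wave equation}, arXiv:2211.13699.

\bibitem{KS} C. Klein and J.-C. Saut, \emph{A numerical approach to blow-up issues for dispersive perturbations of Burgers' equation}, Phys. D 295--296 (2015); arXiv:1401.1390.

\bibitem{Koch} H. Koch, \emph{Self-similar solutions to super-critical gKdV}, Nonlinearity 28 (2015).

\bibitem{Krein} M. G. Krein, \emph{Integral equations on a half-line with kernel depending upon the difference of the arguments}, Amer. Math. Soc. Transl. (2) 22 (1962).

\bibitem{Lan} Y. Lan, \emph{Stable self-similar blow-up dynamics for slightly $L^2$-supercritical generalized KdV equations}, Comm. Math. Phys. 345 (2016).

\bibitem{LPS} F. Linares, D. Pilod and J.-C. Saut, \emph{Dispersive perturbations of Burgers and hyperbolic equations I: local theory}, SIAM J. Math. Anal. 46 (2014).

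\bibitem{MM} Y. Martel and F. Merle, \emph{Blow up in finite time and dynamics of blow up solutions for the $L^2$-critical generalized KdV equation}, J. Amer. Math. Soc. 15 (2002).

\bibitem{MP} Y. Martel and D. Pilod, \emph{Construction of a minimal mass blow up solution of the modified Benjamin-Ono equation}, Math. Ann. 369 (2017).

\bibitem{MRRS} F. Merle, P. Rapha\"el, I. Rodnianski and J. Szeftel, \emph{On blow up for the energy super critical defocusing nonlinear Schr\"odinger equations}, Invent. Math. 227 (2022).

\bibitem{MPV} L. Molinet, D. Pilod and S. Vento, \emph{On well-posedness for some dispersive perturbations of Burgers' equation}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 35 (2018).

\bibitem{OP} S.-J. Oh and F. Pasqualotto, \emph{Gradient blow-up for dispersive and dissipative perturbations of the Burgers equation}, Arch. Ration. Mech. Anal. 248 (2024).

\bibitem{SW0} J.-C. Saut and Y. Wang, \emph{The wave breaking for Whitham-type equations revisited}, SIAM J. Math. Anal. 54 (2022).

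\bibitem{SW} J.-C. Saut and Y. Wang, \emph{Refined wave breaking for the generalized Fornberg-Whitham equation}, arXiv:2602.22924.

\bibitem{Tit} E. C. Titchmarsh, \emph{Introduction to the theory of Fourier integrals}, 2nd ed., Oxford, 1948.

\bibitem{Troy} W. C. Troy, \emph{The existence of bounded solutions of a semilinear heat equation}, SIAM J. Math. Anal. 18 (1987).

\bibitem{Yang} R. Yang, \emph{Shock formation of the Burgers-Hilbert equation}, SIAM J. Math. Anal. 53 (2021).

\end{thebibliography}

\end{document}
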